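# Null limit laws for the two-sample optimal transport cost on the flat torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Central Limit Theorem of González-Delgado, González-Sanz, Cortés and Neuvial for the transport cost between two samples on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ has zero variance when the samples share their law. We determine the fluctuations in that case, for any smooth positive density. For the quadratic cost we obtain the limit law and the asymptotic variance in every dimension $d\ge2$, for any limiting ratio of the sample sizes. The limit is a weighted sum of centered chi-square variables if $d\le3$, and is Gaussian if $d\ge4$. For equal sample sizes and $d\ge5$ we prove asymptotic normality for every power $p>1$ of the distance. We also compute the local power of the Wasserstein permutation test for $d\le3$.

## 1. Introduction

Two samples can be compared through the cost of an optimal transport between their empirical measures. To understand the resulting test, one has to know how this cost fluctuates. The Efron–Stein method of del Barrio and Loubes [2] gives a Central Limit Theorem (CLT) at rate $\sqrt n$. González-Delgado, González-Sanz, Cortés and Neuvial [1, Theorem 2.6] proved such a theorem on the flat torus, for every power $p>1$. Its variance vanishes under the null hypothesis $P=Q$, and the null law is left open in [1, Section 5]; see also [3, Section 7, Problem 3].

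The closest results concern one sample. After work of Ledoux [4] on smoothed empirical measures, Feng and Mordant [5] found the limit law of the quadratic cost between a uniform sample and the uniform measure on $\mathbb T^d$, for $d=2,3,4$. For $d\ge5$, Feng [6] proved a CLT in the same setting and found the variance up to constants. His proof uses the cells of the semi-discrete problem, which have no counterpart between two atomic measures. For two samples there are concentration estimates [7, 8] and precise results on the mean [9], but we know of no null limit law for continuous distributions in dimension $d\ge2$.

This paper treats two samples with a common smooth positive density. Its objectives are (1) to find the limit law and the asymptotic variance of the quadratic cost in every dimension $d\ge2$, and (2) to prove a nondegenerate CLT for every $p>1$ when $d\ge5$ and the samples have the same size.

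The rest of the paper has the following structure.

- Section 2 bounds the optimal displacements, expands the quadratic cost, and shows that the optimal plan is local in high dimension. It ends with the main results, Theorems 2.6 and 2.7.
- Section 3 applies Theorem 2.6 to testing.
- Section 4 lists what remains open.

All proofs are in the Appendix, and the main text explains their ideas.

## 2. Optimal transport between two samples in $\mathbb R^d/\mathbb Z^d$

For $x,y\in\mathbb T^d$, we write $x-y$ for a shortest representative, so that $|x-y|$ is the distance. For $p>1$ let
$$\mathcal T_p(\mu,\nu)=\min_{\pi\in\Pi(\mu,\nu)}\int|x-y|^p\,d\pi=\max_\phi\int\phi\,d\mu+\int\phi^c\,d\nu,$$
where $\phi^c(y)=\min_x\{|x-y|^p-\phi(x)\}$. An *optimal potential* is a maximizer with $\phi=\phi^{cc}$. We associate with it the function
$$b(x)=\max\{|x-y|:\ \phi(x)+\phi^c(y)=|x-y|^p\}.$$
Optimal plans move $x$ by at most $b(x)$, and $|\nabla\phi|\le p\,b^{p-1}$ a.e.

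**Assumption 1.** We have $d\ge2$, and $P=\rho\,dx$ with $\rho\in C^\infty(\mathbb T^d)$ and $\rho>0$. The variables $X_1,\dots,X_n,Y_1,\dots,Y_m$ are independent with law $P$, and $n/(n+m)\to\lambda\in(0,1)$.

This assumption is in force unless stated otherwise. The empirical measures are $P_n$ and $Q_m$, and
$$F=\mathcal T_2(P_n,Q_m),\qquad N=\frac{nm}{n+m},\qquad \varepsilon=\begin{cases}\sqrt{\log n/n},&d=2,\\ n^{-1/d},&d\ge3.\end{cases}$$
The pooled sample is $\xi=(\xi_v)$, with masses $w_v\in\{1/n,1/m\}$. Constants implicit in $\lesssim$ do not depend on $n$, which is taken large. An event is *negligible* if its probability is $O(n^{-K})$ for every $K$. We write $\|\cdot\|_q$ for the norm of $L^q(P)$ and $\|Z\|_{\Omega,q}=(\mathbb E|Z|^q)^{1/q}$, and we omit $q$ when $q=2$.

The operator $L=-\rho^{-1}\operatorname{div}(\rho\nabla\,\cdot)$ has eigenvalues $0=\omega_0<\omega_1\le\cdots$ and an orthonormal basis of eigenfunctions $e_k$ in $L^2(P)$.

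### 2.1. Size of the optimal displacements

Large-scale regularity for optimal transport was developed by Goldman, Huesmann and Otto [10], and for power costs by Koch [11]. For two uniform samples and $d\ge3$, Goldman, Koch and Trevisan [8] bound all moments of the displacement up to logarithms. We need non-uniform densities, and for $p=2$ we cannot afford a logarithm.

**Proposition 2.1.** *Let $p=2$ and $q\ge2$. Let $\mu$ be the empirical measure of $k\in[n,2n]$ independent points of law $P$. Let $\nu$ be a random probability measure with $|\nu-Q_m|\le\varepsilon^2Q_m$. For any optimal potential from $\mu$ to $\nu$, there is a random $\frac1{10}$-Lipschitz function $\ell\ge\varepsilon$ such that*
$$b\le\ell,\qquad(\mu+\nu)\big(B(x,\ell(x))\big)\lesssim\ell(x)^d,\qquad\mathbb E\int\ell^q\,dx\lesssim\varepsilon^q .$$

**Proposition 2.2.** *Let $d\ge3$ and $p>1$. Outside a negligible event, optimal potentials from $P_n$ to $Q_m$ satisfy $\max b\le n^{o(1)}\varepsilon$, with a deterministic $o(1)$.*

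### 2.2. Asymptotic behaviour

The linearization proposed in [12] and justified for the mean in [13] suggests comparing $F$ with a U-statistic. Set
$$G_t(x,y)=\sum_{k\ge1}\frac{e^{-t\omega_k}}{\omega_k}e_k(x)e_k(y),\qquad U_t=\iint_{x\ne y}G_{2t}\,d(P_n-Q_m)^{\otimes2}.$$

**Theorem 2.3.** *For every $d\ge2$, $\ \|F-\mathbb EF-U_{\varepsilon^2}\|_\Omega\lesssim\varepsilon^2/\sqrt n$.*

As in [5], the proof tests the gradient of $F$ against symmetric statistics and removes high frequencies with the Dirichlet form of the product space. A symmetry estimate lets us handle all Hoeffding orders at once.

For $d\ge5$ the remainder has the same order as $U_{\varepsilon^2}$, so the microscopic structure of the optimal plan $\pi$ matters. Tile the torus by cubes of side $1/\lceil(R\varepsilon)^{-1}\rceil$, and let $\Sigma$ be the union of their faces. A *partial plan* $(\pi'_{ij})$ may leave a mass $\mathsf m_v\in[0,w_v]$ unmatched at each point $\xi_v$. The boundary functional (compare [14]) is
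$$F^R=\min_{\pi'}\Big\{\sum_{i,j}\pi'_{ij}|X_i-Y_j|^2+\sum_v\mathsf m_v\operatorname{dist}(\xi_v,\Sigma)^2\Big\}\le F .$$
Its minimizer $\pi^R$ never joins different cubes, so it is computed cube by cube.

**Theorem 2.4.** *Let $d\ge5$, and let $\nabla$ be the gradient in all sample points. Then*
$$\lim_{R\to\infty}\limsup_{n\to\infty}\ \mathbb E\Big[\sum_{i,j}\Big(1+\frac{|X_i-Y_j|^2}{\varepsilon^2}\Big)|\pi_{ij}-\pi^R_{ij}|+\frac n{\varepsilon^2}|\nabla F-\nabla F^R|^2\Big]=0 .$$

This is a Euclidean form of Aldous's asymptotic essential uniqueness [15]. Krishnan and Ray [16] likewise pass from uniqueness to a CLT in a lattice model. Our proof first constructs almost optimal dual variables of size $\varepsilon^2$. Two almost optimal plans that differ would then produce many long alternating paths with small reduced cost. A slight diffusion of the points rules these out.

**Proposition 2.5.** *Let $d\ge3$. Then $\operatorname{Var}F\gtrsim n^{-1-4/d}$, and $\operatorname{Var}\mathcal T_p(P_n,Q_m)\ge n^{-1-2p/d-o(1)}$ for every $p>1$.*

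### 2.3. Limit laws

**Theorem 2.6.** *Under Assumption 1, the following limits hold in law and with convergence of the variances.*

*(i) If $d\in\{2,3\}$, then, with independent standard Gaussian variables $Z_k$,*
$$N(F-\mathbb EF)\longrightarrow\sum_{k\ge1}\frac{Z_k^2-1}{\omega_k}.$$

*(ii) If $d=4$, then, whatever the density,*
$$\frac N{\sqrt{\log n}}(F-\mathbb EF)\longrightarrow\mathcal N\Big(0,\frac1{16\pi^2}\Big).$$

*(iii) If $d\ge5$, then $n^{1/2+2/d}(F-\mathbb EF)\longrightarrow\mathcal N(0,\sigma^2)$, where*
$$\sigma^2=\mathsf a\int\rho^{1-4/d}dx+\frac1{1-\lambda}\Big(\frac{d-2}{2d}\,\mathsf c\Big)^2\operatorname{Var}_P\big(\rho^{-2/d}\big).$$
*The constants $\mathsf a>0$ and $\mathsf c$ depend only on $d$ and $\lambda$, and $\mathsf c=\lim n^{2/d}\,\mathbb EF$ for $\rho\equiv1$.*

**Theorem 2.7.** *Under Assumption 1, let $d\ge5$, $m=n$ and $p>1$. Then $\operatorname{Var}\mathcal T_p(P_n,Q_n)=n^{-1-2p/d+o(1)}$ and, in law,*
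$$\frac{\mathcal T_p(P_n,Q_n)-\mathbb E\mathcal T_p(P_n,Q_n)}{\sqrt{\operatorname{Var}\mathcal T_p(P_n,Q_n)}}\longrightarrow\mathcal N(0,1).$$

Theorem 2.7 does not use a U-statistic expansion. Instead we view the interaction between two points as an operator and bound it from both sides. It is nonnegative by the exchange property of assignments, familiar from valuated matroids [17]. It is dominated by a multiple of $1+\varepsilon^{-2}L^{-1}$ because the cost is semiconcave in the points. We conclude with a martingale CLT, as in [6], using operator norms in the spirit of Chatterjee's second-order Poincaré inequalities [18].

## 3. Two-sample goodness-of-fit tests

The centering $\mathbb EF$ and the eigenvalues depend on the unknown density. The permutation test, which compares $F$ with its values under relabellings of the pooled sample, needs neither and has exact level. Theorem 2.6 gives its power at the parametric scale.

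**Corollary 3.1.** *Let $d\in\{2,3\}$, and let $u$ be bounded with $\int u\,dP=0$. Modify Assumption 1 by giving the $Y_j$ the law $(1+N^{-1/2}u)P$. Let $q_{1-\alpha}$ be the $(1-\alpha)$-quantile of the limit in Theorem 2.6(i). The power of the level-$\alpha$ permutation test based on $F$ converges to*
$$\mathbb P\Big(\sum_{k\ge1}\frac{(Z_k+\langle u,e_k\rangle)^2-1}{\omega_k}>q_{1-\alpha}\Big),$$
*which exceeds $\alpha$ whenever $u\ne0$.*

Thus every direction is detected at distance $N^{-1/2}$. In contrast, the test of [1, Section 3.1] uses finitely many geodesic projections and cannot see alternatives that preserve them.

## 4. Discussion

For smooth positive densities, Theorem 2.6 settles the null fluctuations of the quadratic cost in all dimensions $d\ge2$. Three questions are not settled here.

- For $p\ne2$ we obtain no limit law when $d\le4$ or $m\ne n$. The variance in Theorem 2.7 is determined only up to a factor $n^{o(1)}$.
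- Assumption 1 is stronger than the hypotheses of [1, Theorem 2.6]. It covers bivariate von Mises laws and their finite mixtures, but not supports with a boundary.
- As in [1], the cost is centered at its mean. We do not expand that mean to the precision of the fluctuations.

## Appendix A. Proofs

Symbols introduced inside a proof are local to it unless we refer to them later. We write $\chi_r$ for the periodized, normalized indicator of the ball of radius $r$, and $\mathsf M$ for the Hardy–Littlewood maximal operator.

Each finite transport problem below has a.s. a unique optimal plan. Indeed, the difference between the costs of two vertices of the feasible polytope is piecewise analytic, with a nonzero mixed derivative. The gradient of the optimal value is a.e. obtained by differentiating with the plan frozen.

We use standard elliptic regularity for $L$, Weyl's law, and two consequences of the Gaussian heat kernel bounds. For $t\le1$,
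$$\#\{k:\omega_k\le s\}\sim\frac{|B_1|s^{d/2}}{(2\pi)^d},\qquad\gamma_t:=\sup|G_t|\lesssim t^{1-d/2},\qquad|\nabla_xG_t(x,y)|\lesssim(\sqrt t+|x-y|)^{1-d}.\tag{A.1}$$
For $d=2$ the middle bound is replaced by $\gamma_t\lesssim\log(2/t)$. Finally, $\mathcal L=\sum_vL_v$, where $L_v$ acts on the variable $\xi_v$.

### A.1. Proofs of Section 2

#### Proof of Proposition 2.1

Lift to $\mathbb R^d$. The function $\Phi=(|x|^2-\phi)/2$ is convex and $b(x)=\max_{y\in\partial\Phi(x)}|y-x|$. Put $V=-\nabla\phi/2$. We fix a small $\delta$ and then $\eta\ll\delta$. Until the last step, implicit constants depend on neither.

*Step 1: definition of $\ell$.* Call a dyadic cube $D$ balanced if $\mu(D)/P(D)$ and $Q_m(D)/P(D)$ lie in $[1-\eta,1+\eta]$. Let $s(z)$ be the maximum of $\varepsilon$ and the sides of the unbalanced cubes whose closure contains $z$. Chernoff's bound gives $\mathbb Es(z)^q\le C_\eta\varepsilon^q$. Set
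$$a=\max(b/\delta,\,s/\eta),\qquad\ell(x)=\max_z\{a(z)-|x-z|/10\}.$$
The maximum is attained because $a$ is upper semicontinuous.

If two measures tend weakly to $P$, their normalized potentials tend to a constant, so $\max b\to0$. Hence $\max\ell\le\eta$ outside a negligible event. On that event we redefine $\ell\equiv\sqrt d$. From now on assume $\ell\le\eta$.

Let $\mathcal D$ be the tiling by the maximal dyadic cubes $D$ of side at most $\delta\min_D\ell$. Their sides exceed $\delta\ell/3>s$, so they are balanced. This gives the first two bounds. They imply, for $h\ge0$,
$$\int h\,d(\mu+\nu)\lesssim\int\sup_{B(x,\ell(x))}h\ dx.\tag{A.2}$$

*Step 2: oscillation of the displacement.* There is $C_0=C_0(d)\ge1$ such that, for $\eta$ small enough,
$$|(y-z)-(y'-z')|\le C_0\delta|z-z'|+\delta^2\ell(x)\tag{A.3}$$
whenever $z,z'\in B(x,\ell(x))$, $y\in\partial\Phi(z)$ and $y'\in\partial\Phi(z')$.

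Otherwise take counterexamples with $\eta\to0$, so that also $\varepsilon\le\eta^2\to0$. Rescale so that $x=0$, $\ell(x)=1$ and $\rho(x)=1$. On $B_5$ we have $b\le2\delta$ and $s\le2\eta$, so both marginals converge there to Lebesgue measure. No mass enters $B_4$ from outside $B_5$.

Along a subsequence, $\Phi$ therefore converges, up to constants, to an Alexandrov solution of $\det D^2\Phi=1$ in $B_3$ with $|\partial\Phi(z)-z|\le2\delta$. For small $\delta$, the interior estimates of Pogorelov and Schauder [19, Chapter 3] show that this solution is smooth in $B_2$ and satisfies $|D^2\Phi-I|\le C_0\delta$ there. The subdifferentials then converge uniformly on $B_1$, a contradiction.

*Step 3: duality.* A maximizer $z$ in the definition of $\ell(x)$ satisfies $\ell(z)=a(z)\ge\ell(x)$ and $|x-z|\le10\ell(z)$. Vitali's lemma gives such points $z_k$, with $\ell_k=\ell(z_k)$, for which the balls $B(z_k,10\ell_k)$ are disjoint and $\int\ell^q\lesssim\sum\ell_k^{q+d}$. The indices with $\ell_k=s(z_k)/\eta$ contribute at most $C_\eta\|s\|_q^q$. Let $I$ be the set of the remaining indices, for which $b(z_k)=\delta\ell_k$.

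For $k\in I$, (A.3) gives a unit vector $u_k$ with $u_k\cdot V\ge\delta\ell_k/2$ on $B(z_k,\ell_k/(4C_0))$. Let $\zeta$ be the sum over $I$ of $\ell_k^{q-1}u_k$ times a standard bump of height one on that ball. Then $|D^j\zeta|\lesssim\ell^{q-1-j}$ for $j\le2$. Solve $\operatorname{div}(\rho\nabla g)=\operatorname{div}(\rho\zeta)$ with $\int g=0$. Since $V$ is a periodic gradient,
$$\delta\sum_I\ell_k^{q+d}\lesssim\int\zeta\cdot V\,dP=\int\nabla g\cdot V\,dP.$$

Let $\Gamma(x)=\sup_{B(x,\ell(x))}\big(|g|+|\nabla g|+\ell(x)|D^2g|\big)$. Interior estimates give $\Gamma\lesssim\mathsf M|g|+\mathsf M|\nabla g|+\ell^{q-1}$. The Calderón–Zygmund estimate then gives $\|\Gamma\|_{q'}\lesssim\|\ell\|_q^{q-1}$.

On a cube of $\mathcal D$, the displacement is $O(\delta\ell)$ and, by (A.3), oscillates by $O(\delta^2\ell)$. Also $\nabla g$ oscillates by $O(\delta\Gamma)$, and the masses of $\mu$ and $P$ agree up to a factor $1+O(\delta)$. Using these facts and Taylor's formula, with $\pi$ an optimal plan,
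$$\int\nabla g\cdot V\,dP=\int\nabla g(x)\cdot(y-x)\,d\pi+O\Big(\delta^2\!\int\ell\Gamma\Big)=\int g\,d(\nu-\mu)+O(\delta^2\|\ell\|_q^q).$$

By (A.2), replacing $\nu$ by $Q_m$ and $g$ by $g*\chi_\varepsilon$ changes the last integral by $O(\varepsilon\|\Gamma\|_1)$. Hence that integral is $\lesssim(\varepsilon+\|W\|_q)\|\ell\|_q^{q-1}$, where $W=\nabla\Delta^{-1}(Q_m-\mu)*\chi_\varepsilon$. The kernel defining $W$ is $O((\varepsilon+|x|)^{1-d})$, so Rosenthal's inequality gives $\mathbb E\|W\|_q^q\lesssim\varepsilon^q$. Altogether,
$$\|\ell\|_q^q\lesssim\delta\|\ell\|_q^q+\delta^{-1}(\varepsilon+\|W\|_q)\|\ell\|_q^{q-1}+C_\eta\|s\|_q^q .$$
For small $\delta$ this yields $\|\ell\|_q\lesssim\varepsilon+\|W\|_q+\|s\|_q$. ∎

#### Proof of Proposition 2.2

Put $\beta=\varepsilon\log n$. By [20, Theorem 1.1], outside a negligible event both $\mu=P_n$ and $\nu=Q_m$ are within $\infty$-Wasserstein distance $\beta$ of $P$. The rest of the proof is deterministic. After lifting to $\mathbb R^d$, set
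$$\mathcal E(x,r)=r^{-d}\int_{B(x,r)\times\mathbb R^d}|x'-y'|^p\,d\pi,\qquad\mathcal E(r)=\sup_x\mathcal E(x,r).$$

Let $y$ attain $b(x)$, let $2s\le b(x)$, and put $e=(y-x)/b(x)$. Let $(x',y')\in\operatorname{supp}\pi$ with $x'\in B(x+2se,s)$. Cyclical monotonicity gives
$$b(x)^p-(b(x)-s)^p\le(|x'-y'|+3s)^p-|x'-y'|^p,$$
so $b(x)\lesssim s+|x'-y'|$. The ball has $\mu$-mass $\gtrsim s^d$ if $s\ge2\beta$. Hence
$$b(x)^p\lesssim s^p+\mathcal E(x,s)\qquad(s\ge6\beta).\tag{A.4}$$

*Claim.* There is $C_0\ge2$ such that for each $M\ge2$ there is $\delta>0$ with the following property. If $\mathcal E(r)\le\theta^p$, $\beta\le\delta\theta$, $\theta\le\delta r$ and $r\le\delta$, then $\mathcal E(r/M)\le(C_0\theta)^p$.

Take counterexamples with $\delta\to0$, and rescale so that $r=1$, the offending center is $0$, and $\rho(0)=1$. Both marginals converge locally to Lebesgue measure. By (A.4), $\max b\to0$, and $x\mapsto\theta^{-1}\sup_{B(x,2\beta)}b$ is bounded in $L^p_{\rm loc}$. Pass to a subsequence along which:

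- $u=\theta^{1-p}(\phi-\text{const})$ converges weakly in $W^{1,p'}_{\rm loc}$ to some $\bar u$;
- $\theta^{-1}\int(y-x)\delta_x\,d\pi$ converges weakly to some $j\in L^p_{\rm loc}$.

Since $\beta/\theta\to0$, testing $\mu-\nu$ against smooth functions gives $\operatorname{div}j=0$. For smooth compactly supported $\chi\ge0$, the identity $\phi(x)+\phi^c(y)=|x-y|^p$ on $\operatorname{supp}\pi$ gives
$$\theta^{-p}\!\int\chi(x)|x-y|^pd\pi=\frac1\theta\int\chi u\,d(\mu-\nu)+\frac1\theta\int(\chi(y)-\chi(x))u(y)\,d\pi+\theta^{-p}\!\int\chi(x)(\phi+\phi^c)(y)\,d\pi .$$
The first term is $O(\beta/\theta)$. The second tends to $\int\bar u\nabla\chi\cdot j=-\int\chi\nabla\bar u\cdot j$, because $u$ converges strongly in $L^{p'}_{\rm loc}$ and its oscillation at scale $\beta$ tends to zero in $L^{p'}_{\rm loc}$.

In the third term $\phi+\phi^c\le0$. For an upper bound we may thus replace $\chi(x)$ by $\chi'(y)$, where $\chi'\ge0$ is smooth and $\chi'<\chi$ on $\operatorname{supp}\chi'$. For any smooth field $\zeta$,
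$$(\phi+\phi^c)(y)\le\theta^p|\zeta(y)|^p+\phi(y)-\phi(y+\theta\zeta(y)).$$
Replacing $\nu$ by $P$ again costs $O(\beta/\theta)$, so the upper limit of the third term is at most $\int\chi'(|\zeta|^p-\zeta\cdot\nabla\bar u)$. Let $H$ be the Legendre transform of $|\cdot|^p$. Optimizing in $\zeta$ and $\chi'$ gives
$$\limsup\theta^{-p}\!\int\chi(x)|x-y|^pd\pi\le\int\chi\,\big(-\nabla\bar u\cdot j-H(\nabla\bar u)\big)\le\int\chi|j|^p .$$

By lower semicontinuity these are equalities. Hence $j=-\nabla H(\nabla\bar u)$, and $\bar u$ is $p'$-harmonic. The interior gradient bound for $p'$-harmonic functions [21] bounds $|j|$ on $B_1$ by a constant independent of $M$. The last display then bounds $\limsup\theta^{-p}\mathcal E(0,1/M)$ independently of $M$. This proves the claim.

Apply the claim successively with $r_k=\delta M^{-k}$ and $\theta_k=C_0^k\theta_0$. Since $\mathcal T_p(\mu,\nu)\le(2\beta)^p$, we may start from $\theta_0=C_\delta\beta$. Stop at the first $k$ with $\theta_k>\delta r_k$. By (A.4) with $s=r_{k-1}$,
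$$\max b\le C_M\theta_k\le C_M'\,\beta^{\,1-\log C_0/\log(C_0M)} .$$
Since $M$ is arbitrary, the result follows. ∎

#### Proof of Theorem 2.3

Define the matrix-valued measure
$$S=\iint_0^1(1-s)(y-x)^{\otimes2}\,\delta_{x+s(y-x)}\,ds\,d\pi .$$
For any plan $\pi$ from $\mu$ to $\nu$, Taylor's formula reads
$$\int\nabla g(x)\cdot(x-y)\,d\pi=\int g\,d(\mu-\nu)+\int D^2g:dS.\tag{A.5}$$
In the setting of Proposition 2.1, a segment that meets $B(x,\varepsilon)$ starts in $B(x,3\ell(x))$. Thus $|S|(B(x,\varepsilon))\lesssim\ell(x)^{d+2}$. Together with (A.2), this gives, for every $q$ and $r\ge\varepsilon$,
$$\mathbb E\int|x-y|^qd\pi\lesssim\varepsilon^q,\qquad\mathbb E\big\||S|*\chi_r\big\|_q^q\lesssim\varepsilon^{2q}.\tag{A.6}$$

If $g=e^{-tL}g'$ with $t\le1$, elliptic regularity gives $\|D^{2+j}g\|\lesssim t^{-j/2}\|Lg'\|$ for all $j$. By Sobolev's inequality on balls, $\sup_{B(\cdot,2\sqrt t)}|D^3g|$ has norm $\lesssim t^{-1/2}\|Lg'\|$. Hence, for any matrix-valued measure $S'$ and $r\le\sqrt t$,
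$$\Big|\int D^2g:dS'\Big|\lesssim\|Lg'\|\Big(\|S'*\chi_r\|+\frac r{\sqrt t}\big\||S'|*\chi_r\big\|\Big).\tag{A.7}$$

Let $Z$ be a centered function of $\xi$, symmetric within each sample, with $\|Z\|_\Omega=1$. Put $W=\mathcal L^{-1}e^{-t\mathcal L}Z$. Then $\mathbb E[Ze^{-t\mathcal L}F]=\sum_v\mathbb E[\nabla_vF\cdot\nabla_vW]$, and the first sample contributes
$$2\,\mathbb E\sum_{i,j}\pi_{ij}(X_i-Y_j)\cdot\nabla_iW .\tag{A.8}$$
The operators $L_v$ commute and are nonnegative. The symmetry of $Z$ therefore gives
$$\|L_1\mathcal L^{-1}Z\|_\Omega^2\le\frac1n,\qquad\|\nabla_1\nabla_2\mathcal L^{-1}Z\|_\Omega^2=\mathbb E[Z\,L_1L_2\mathcal L^{-2}Z]\le\frac1{n(n-1)}.\tag{A.9}$$

Let $g(x)$ be $W$ with $X_1$ replaced by $x$. By (A.9), $g=e^{-tL}g'$ with $\mathbb E\|Lg'\|^2\le1/n$. We replace $\nabla_iW$ by $\nabla g(X_i)$ in (A.8). This changes nothing for $i=1$. For $i\ge2$, symmetry shows that $\nabla g(X_i)$ is the value of $\nabla_iW$ when $X_1$ is moved to $X_i$.

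Cauchy–Schwarz in the eigenbasis gives $\operatorname{osc}(e^{-tL}h)\le2\sqrt{\gamma_{2t}}\,\|\nabla h\|$ for any $h$. Applying this to $\nabla_iW$ in the variable $X_1$, and using (A.9),
$$\|\nabla_iW-\nabla g(X_i)\|_\Omega\lesssim\sqrt{\gamma_{2t}}/n .$$
By (A.5) and (A.6), the quantity (A.8) thus equals
$$2\,\mathbb E\int g\,d(P_n-Q_m)+2\,\mathbb E\int D^2g:dS+O(\varepsilon\sqrt{\gamma_{2t}}/n).$$

We have $\mathbb Eg(X_1)=0$. For any other point $\xi_v$, expansion in the product eigenbasis gives $2\,\mathbb Eg(\xi_v)=\mathbb E[Z\,G_{2t}(X_1,\xi_v)]$. Let $g^*$ and $S^*$ be defined with the samples exchanged. Adding the two contributions,
$$\mathbb E[Z(e^{-t\mathcal L}F-U_t)]=2\,\mathbb E\int D^2g:dS+2\,\mathbb E\int D^2g^*:dS^*+O(\varepsilon\sqrt{\gamma_{2t}}/n).\tag{A.10}$$

For $t=\varepsilon^2$, the right side is $O(\varepsilon^2/\sqrt n)$ by (A.1), (A.6) and (A.7). Take the supremum over $Z$. It remains to note that
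$$\|F-e^{-t\mathcal L}F\|_\Omega^2\le t\,\mathbb E|\nabla F|^2\le4t\,\mathbb EF/N\lesssim\varepsilon^4/n.\qquad∎$$

The proof of Theorem 2.4 needs two lemmas. The first is also used for Theorem 2.7.

**Lemma A.1.** *Let $J$ be a Lipschitz function of independent points $\xi_v$ of law $P$. Suppose that $D^2J\le\operatorname{diag}(H_vI)$ in distributions, with integrable functions $H_v$. Let $a_v$ be smooth vector fields and $h_v=-\rho^{-1}\operatorname{div}(\rho a_v)$. Then*
$$\sum_{v\ne v'}\mathbb E[Jh_v(\xi_v)h_{v'}(\xi_{v'})]\le\sum_v\mathbb E\Big[H_v|a_v(\xi_v)|^2+\frac{\operatorname{div}(\rho\,a_v\otimes a_v)}\rho(\xi_v)\cdot\nabla_vJ\Big].$$

*Proof.* Evaluate the matrix inequality on the vector $(a_v(\xi_v))_v$ and integrate against $\prod\rho(\xi_v)$. Integrate by parts twice off the diagonal and once on it. ∎

**Lemma A.2.** *Let $d\ge5$. There are functions $\phi_v$ of $\xi$ such that $\phi_{X_i}+\phi_{Y_j}\le|X_i-Y_j|^2$ for all $i,j$, and*
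$$\mathbb E\sum_vw_v\phi_v^2\lesssim\varepsilon^4,\qquad\mathbb E\sum_vw_v\phi_v\ge\mathbb EF-C\varepsilon^3 .$$

*Proof.* *Step 1: a relaxed problem.* Extend the first sample with independent points. For $n\le k\le n(1+\varepsilon^2)$, let $J_k(x_1,\dots,x_k)$ be $n$ times the least quadratic cost of a plan with first marginal $\frac1n\sum\delta_{x_i}$ and second marginal between $Q_m$ and $(1+\varepsilon^2)Q_m$. With $\mathbf X=(X_2,\dots,X_k)$, set
$$K(x,y)=J_{k+1}(\mathbf X,x,y)-J_k(\mathbf X,x)-J_k(\mathbf X,y)+J_{k-1}(\mathbf X).$$
Adding or removing a point requires rerouting a mass at most $1/n$, so $|K|\lesssim1$.

Moreover $K\ge0$, as in Shapley [22]. View plans as flows from the first sample, through the second, to a sink. Decompose the difference between the optimal flows for $(\mathbf X,x,y)$ and for $\mathbf X$, without cancellation, into paths from $x$, paths from $y$, and cycles. Adding the paths from $x$ to the flow for $\mathbf X$ gives a feasible flow for $(\mathbf X,x)$. Adding the rest instead gives one for $(\mathbf X,y)$. The sum of the costs is unchanged.

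In particular $k\mapsto\mathbb EJ_k$ is convex. By convexity of $\mathcal T_2$, we have $\mathbb EJ_k\le k\,\mathbb E\mathcal T_2(P_k,Q_m)\le k\,\mathbb EF$. Duality gives $J_k/n\ge F-\varepsilon^2\operatorname{osc}\phi$ for an optimal potential $\phi$ from $P_n$ to $Q_m$. Proposition 2.1 and Morrey's inequality give $\mathbb E\operatorname{osc}\phi\lesssim\varepsilon$. Hence
$$|\mathbb EJ_k/n-\mathbb EF|\lesssim\varepsilon^3 .\tag{A.11}$$
A convex sequence of length $n\varepsilon^2$ and oscillation $O(n\varepsilon^3)$ has a second difference that is $O(\varepsilon^{d-1})$. We fix $k$ with $\iint\mathbb EK\lesssim\varepsilon^{d-1}$.

*Step 2: decay of $K$.* We have $D^2J_{k+1}\le2I$ and $|\nabla_iJ_{k+1}|\lesssim1$. For $z\in\mathbb Z^d\setminus\{0\}$, apply Lemma A.1 with $\rho a=z\sin(2\pi z\cdot x)/|z|^2$, then with the cosine, and add. The sum of the two tensors $\rho\,a\otimes a$ is $z\otimes z/(|z|^4\rho)$, so
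$$\iint\cos(2\pi z\cdot(x-y))\,\mathbb EK(x,y)\,dx\,dy\lesssim\frac1{n|z|^2}.$$
Let $K_r=(K(X_1,\cdot)*\chi_r)(X_1)$ for $\varepsilon\le r\le\sqrt d$. Since $K\ge0$, we may bound $\chi_r$ by a multiple of the flat heat kernel at time $r^2$. This gives
$$\mathbb EK_r\lesssim\varepsilon^{d-1}+r^{2-d}/n\lesssim\varepsilon^4/r^2.\tag{A.12}$$

*Step 3: the cost of one point.* Let $f_1(x)=J_k(\mathbf X,x)$ and $f_0(x)=J_{k+1}(X_1,\mathbf X,x)$, each centered in $x$ under $P$. Then $f_0-f_1$ is the centered version of $K(X_1,\cdot)$, and $\mathbb E\|K(X_1,\cdot)\|^2\lesssim\varepsilon^{d-1}\le\varepsilon^4$. Put $M^2=\varepsilon^4+\mathbb E\|f_1\|^2$, so that $\mathbb E\|f_0\|^2\lesssim M^2$. We show that $M\lesssim\varepsilon^2$.

Let $\tilde\pi$ be the optimal plan for $J_k(X_1,\dots,X_k)$, normalized to mass one, and let $\tilde\nu$ be its second marginal. Proposition 2.1 applies to it, so $\|\nabla f_1(X_1)\|_{\Omega,q}\lesssim\varepsilon$ for every $q$. Put $t=\varepsilon^2$ and $g_i=L^{-1}e^{-tL}f_i$. Since $f_1$ is independent of $X_1$,
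$$\mathbb E[\nabla f_1\cdot\nabla g_1(X_1)]=\mathbb E\langle f_1,e^{-tL}f_1\rangle\ge M^2-C\varepsilon^4 .$$

Since $g_0$ is symmetric in $X_1,\dots,X_k$, (A.5) gives
$$\tfrac12\mathbb E[\nabla f_1\cdot\nabla g_0(X_1)]=\mathbb E\int g_0\,d(P_k-Q_m)+\mathbb E\int g_0\,d(Q_m-\tilde\nu)+\mathbb E\int D^2g_0:dS.$$
Each term is $O(\varepsilon^2M)$:

- For the first, use $\mathbb E\|\int G_t(x,\cdot)\,d(P_k-Q_m)(x)\|^2\lesssim n^{-1}\sum_{j\ge1}\omega_j^{-2}e^{-2t\omega_j}\lesssim\varepsilon^4$.
- For the second, use $|Q_m-\tilde\nu|\le\varepsilon^2Q_m$ and $\mathbb E\|e^{-tL}Q_m\|^2\lesssim1$.
- For the third, use (A.6) and (A.7).

It remains to compare $g_0$ with $g_1$. By exchangeability and Hölder's inequality,
$$\mathbb E(|f_0|^{3/2}*\chi_r)(X_1)=\mathbb E\int|f_0|^{3/2}(P_k*\chi_r)\,dx\lesssim M^{3/2}.$$
The same bound holds for $f_1$ by independence, so $\|K_r\|_{\Omega,3/2}\lesssim M$. Interpolation with (A.12) gives $\|K_r\|_{\Omega,12/11}\lesssim\varepsilon^3r^{-3/2}M^{1/4}$. By (A.1), $|\nabla(g_0-g_1)(X_1)|\lesssim\sum_rrK_r$, summed over $r=2^j\varepsilon\le\sqrt d$. Thus
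$$\mathbb E|\nabla f_1\cdot\nabla(g_0-g_1)(X_1)|\lesssim\varepsilon^{7/2}M^{1/4}.$$
We obtain $M^2\lesssim\varepsilon^4+\varepsilon^2M+\varepsilon^{7/2}M^{1/4}$, hence $M\lesssim\varepsilon^2$.

*Step 4: dual variables.* For $\psi\in\mathbb R^m$ let $\phi(x)=\min_j\{|x-Y_j|^2-\psi_j\}$. Linear programming duality gives
$$\frac{J_k}n=\max_\psi\Big\{\frac1n\sum_{i\le k}\phi(X_i)+\int(\psi-\varepsilon^2\psi_-)\,dQ_m\Big\}.$$
Take the maximizer of least norm, which is symmetric in the $X_i$. Then $\phi$ is an optimal potential for $\tilde\pi$, and $\phi(x)-\phi(X_1)\le f_1(x)-f_1(X_1)$ for all $x$.

On $B(x,\ell(x))$ the function $\phi$ oscillates by $O(\ell(x)^2)$. By (A.2),
$$\mathbb E\operatorname{Var}_{P_k}\phi=\mathbb E\iint(\phi(x)-\phi(x'))_+^2\,dP_k\,dP_k\lesssim\mathbb E\int(\phi(x)-\phi(X_1))_+^2\,dP(x)+\varepsilon^4\lesssim\varepsilon^4 .$$
Shift $\phi$ and $\psi$ by opposite constants so that $\int\phi\,dP_k=0$. By symmetry $\mathbb E\int\phi^2dP_n\lesssim\varepsilon^4$. Since $\psi(y)=|x-y|^2-\phi(x)$ on $\operatorname{supp}\tilde\pi$, also $\mathbb E\int\psi^2dQ_m\lesssim\varepsilon^4$.

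Finally $\int\phi\,dP_n+\int\psi\,dQ_m\ge J_k/n-\varepsilon^2\operatorname{osc}\phi$, and (A.11) applies. Take conditional expectations of $\phi(X_i)$ and $\psi_j$ given $\xi$. ∎

#### Proof of Theorem 2.4

For an edge $e=\{v,v'\}$ joining the two samples, write $c_e=|\xi_v-\xi_{v'}|^2$. Let $\mathsf m_v$ be the unmatched masses of $\pi^R$. The expected mass within distance $\sqrt R\,\varepsilon$ of $\Sigma$ is $O(R^{-1/2})$. The unmatched mass elsewhere is at most $F/(R\varepsilon^2)$. Thus $\mathbb E\sum\mathsf m_v\lesssim R^{-1/2}$.

*Step 1: diffusing the points.* Run independent stationary diffusions $d\xi_v=\nabla\log\rho\,du+\sqrt2\,dB_v$ from $\xi(0)=\xi$. With $\phi_v$ from Lemma A.2, set
$$\phi_v^u=e^{-u\mathcal L}\phi_v,\qquad a_v=\phi_v^u(\xi(u))-\phi_v^{2u}(\xi).$$
Then $\mathbb Ea_v^2=\|\phi_v^u\|_\Omega^2-\|\phi_v^{2u}\|_\Omega^2$, which telescopes over dyadic $u$. Given a large integer $J$, we can therefore choose $u=\tau\varepsilon^2$ with $4^{-J}\le\tau\le2^{-J}$ and
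$$\mathbb E\sum_vw_v|a_v|\lesssim\varepsilon^2J^{-1/2}.\tag{A.13}$$

Let $\hat c_e\ge c_e(\xi(u))$ be the squared length at time $u$ of the continuously lifted edge. Then $\hat c_e=c_e+A_e+O(u+|B_v(u)|^2+|B_{v'}(u)|^2)$, where
$$A_e=2\sqrt2\,(\xi_v-\xi_{v'})\cdot(B_v(u)-B_{v'}(u)).$$
Hence $\mathbb E[\hat c_e\mid\xi]\le c_e+C_1u$, and so $\phi^u_v+\phi^u_{v'}\le c_e+C_1u$ for every $u$. The two slacks
$$s_e=c_e+2C_1u-(\phi_v^{2u}+\phi_{v'}^{2u})(\xi),\qquad s_e'=\hat c_e+C_1u-(\phi_v^u+\phi_{v'}^u)(\xi(u))$$
are therefore nonnegative, and $\mathbb E[s_e'\mid\xi]\le s_e$. Subtracting them,
$$A_e=a_v+a_{v'}+r_e,\qquad\mathbb E\big[|r_e|\,\big|\,\xi\big]\le2s_e+Cu.\tag{A.14}$$
Both $\pi$ and $\pi^R$ cost at most $F$. Lemma A.2 and Cauchy–Schwarz on the unmatched mass give
$$\mathbb E\sum_e(\pi_e+\pi_e^R)s_e\lesssim u+\varepsilon^3+R^{-1/4}\varepsilon^2\lesssim u,\tag{A.15}$$
once $R$ and $n$ are large in terms of $J$.

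*Step 2: alternating paths.* Orient $e$ from the first sample to the second if $\pi_e>\pi_e^R$, and the other way otherwise. The flow $|\pi_e-\pi^R_e|$ passes a mass at most $w_v$ through each $v$. Decompose it into simple cycles and simple paths. The paths have total weight at most $\sum\mathsf m_v$.

Put $h=\lceil1/(\tau\sqrt J)\rceil$. We use two kinds of *pieces*:

- each cycle of length at most $h$, with its own weight;
- each run of $h$ consecutive edges in a path or in a longer cycle, with $1/h$ times the weight of that path or cycle.

The pieces through $e$ have total weight at most $|\pi_e-\pi_e^R|$. Those with an endpoint at $v$ have total weight at most $2w_v/h$. Let $A_\gamma$ be the alternating sum of the $A_e$ along a piece $\gamma$, and let $m_\gamma$ be its weight. In (A.14) the terms $a_v$ cancel at interior vertices. So (A.13) and (A.15) give
$$\mathbb E\sum_\gamma m_\gamma|A_\gamma|\lesssim u+\frac{\varepsilon^2}{h\sqrt J}\lesssim\tau\varepsilon^2.\tag{A.16}$$

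Given $\xi$, the variable $A_\gamma$ is centered Gaussian. For an interior vertex $v$, the coefficient of $B_v(u)$ is $2\sqrt2$ times the difference between lifts of its two neighbours. Let $v^+$ be the successor of $v$, and let $D_v$ be the distance from $\xi_v$ to the nearest other point. Then
$$\mathbb E\big[|A_\gamma|\,\big|\,\xi\big]\gtrsim\sqrt{u/h}\sum_{v\text{ interior}}D_{v^+}.$$

Let $\theta$ be the expectation of $\sum_\gamma m_\gamma\,\#\{\text{interior vertices of }\gamma\}$. Counting runs gives
$$\theta\ge\tfrac12\mathbb E\sum_e|\pi_e-\pi_e^R|-ChR^{-1/2}.$$
Each vertex occurs as $v^+$ with total weight at most its mass. Also $\mathbb E\sum w_v\mathbf 1\{D_v\le x\varepsilon\}\lesssim x$. Taking $x$ to be a small multiple of $\theta$ shows that the left side of (A.16) is $\gtrsim\sqrt{\tau/h}\,\varepsilon^2\theta^2$. Thus $\theta^2\lesssim\sqrt{\tau h}\lesssim J^{-1/4}$. Since $h\le4^J+1$, letting $n$, then $R$, then $J$ tend to infinity proves that $\mathbb E\sum|\pi_e-\pi_e^R|\to0$.

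*Step 3: costs and gradients.* Since $F^R\le F$,
$$E:=\sum_ec_e|\pi_e-\pi_e^R|+\sum_v\mathsf m_v\operatorname{dist}(\xi_v,\Sigma)^2\le2\sum_ec_e(\pi_e-\pi_e^R)_+ .$$
By Step 2, Cauchy–Schwarz and (A.6), $\varepsilon^{-2}\mathbb EE\to0$. Cauchy–Schwarz at each vertex gives $|\nabla F-\nabla F^R|^2\lesssim E/n$. ∎

#### Proof of Proposition 2.5

We may assume $n\le m$. Let $J=n\varepsilon^{-p}\mathcal T_p(P_n,Q_m)$, $z=X_1-X_2$, $\hat z=z/|z|$ and $r=\delta\varepsilon$ with $\delta\le1$. The variable
$$Z=\frac{\operatorname{div}_z[z(1-|z|/r)_+]}{\rho(X_1)\rho(X_2)}$$
is centered in each of $X_1$ and $X_2$, and $\mathbb EZ^2\lesssim r^d$. Bessel's inequality gives $\operatorname{Var}J\ge\binom n2(\mathbb E[JZ])^2/\mathbb EZ^2$.

Let $\mathbb Q$ be the probability with density proportional to $|z|(1-|z|/r)_+/(\rho(X_1)\rho(X_2))$. Integration by parts yields
$$\operatorname{Var}J\gtrsim n\,\delta^{d+2}I^2,\qquad I=\varepsilon\,\mathbb E_{\mathbb Q}[\hat z\cdot(\nabla_1J-\nabla_2J)].\tag{A.17}$$
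Under $\mathbb Q$, the point $X_1$, the direction $\hat z$ and the second sample are independent, and $\hat z$ is uniform.

From now on measure lengths in units of $\varepsilon$, and write $c=|\cdot|^p$. Let $\alpha_i=n\pi_{i\,\cdot}$ be the law of the target of $X_i$. Let $B$ be one plus the largest displacement of $X_1$ or $X_2$. By Propositions 2.1 and 2.2, $\|B\|_{\Omega,2q}\le\Theta$, where $\Theta=C_q$ if $p=2$ and $\Theta=n^{o(1)}$ in general. Exchangeability and Cauchy–Schwarz with the number of points near $X_1$ give $\mathbb E_{\mathbb Q}B^q\lesssim\delta^{-d}\Theta^q$. Put $D=C\Theta\delta^{-d/q}$ with $q\ge p$, so that $\mathbb Q(B>D)\le1/4$ and $\mathbb E_{\mathbb Q}B^p\le D^p$.

Let $\kappa=\min(p-1,1)$ and $w(y,y')=\hat z\cdot(\nabla c(X_1-y)-\nabla c(X_1-y'))$. Cyclical monotonicity gives $w\le C\delta^\kappa B^p$ on the support of $\alpha_1\otimes\alpha_2$. Consequently
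$$I\le-\mathbb E_{\mathbb Q}\iint|w|\,d\alpha_1d\alpha_2+C\delta^\kappa D^p .$$
The atoms of $\alpha_1+\alpha_2$ are at most $n/m\le1$, so $\alpha_1\otimes\alpha_2$ gives mass at least $1/2$ to $\{y\ne y'\}$.

The expected number of pairs $Y_j\ne Y_l$ in $B(X_1,D)$ is $O(D^{2d})$, and only $O(D^dx^d)$ of them are within distance $x$. For the other pairs, the two values of $\nabla c$ differ by at least a constant times a fixed power of $x/D$. A union bound over the uniform direction $\hat z$ gives $C_1=C_1(d,p)$ such that, with $\mathbb Q$-probability at least $3/4$, all these pairs satisfy $|w|\gtrsim D^{-C_1}$. Hence
$$I\le-c_1D^{-C_1}+C\delta^\kappa D^p$$
for some $c_1>0$.

Take $q=2d(C_1+p)/\kappa$, and take $\delta$ to be a small multiple of $\Theta^{-2(C_1+p)/\kappa}$. The first term dominates, and (A.17) gives $\operatorname{Var}J\gtrsim n\Theta^{-C}$. ∎

#### Proof of Theorem 2.6

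*Parts (i) and (ii).* We have
$$NU_t=\sum_{k\ge1}\frac{e^{-2t\omega_k}}{\omega_k}\Big[\Big(\sqrt N\int e_k\,d(P_n-Q_m)\Big)^2-N\sum_vw_v^2e_k(\xi_v)^2\Big].\tag{A.18}$$
The brackets are orthogonal, and their common variance tends to $2$. Any finite number of them converge jointly to the variables $Z_k^2-1$. For $d\le3$ we have $\sum\omega_k^{-2}<\infty$ and $\varepsilon^2\sqrt n\to0$, so Theorem 2.3 gives (i).

For $d=4$ and $t=\varepsilon^2=n^{-1/2}$, Weyl's law gives
$$\operatorname{Var}(NU_t)\sim2\sum_{k\ge1}\omega_k^{-2}e^{-4t\omega_k}\sim\frac{\log n}{16\pi^2}.$$
Expand $\mathbb E(NU_t)^4$ over multigraphs with four edges.

- Pairs of disjoint double edges contribute $(3+o(1))\operatorname{Var}(NU_t)^2$.
- Four-cycles contribute $O(\sum\omega_k^{-4})=O(1)$.
- All other nonzero terms involve at most three points, and contribute $O(n^{-1}\gamma_{2t}^2\log n)=O(\log n)$.

A degenerate U-statistic of order two is asymptotically normal if its standardized fourth moment tends to $3$ and each variable carries a vanishing share of the variance [23, Theorem 2.1]. Since $N\varepsilon^2/\sqrt n=O(1)$, Theorem 2.3 gives (ii).

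*Part (iii).* Put $t=T\varepsilon^2$. Limits are taken first in $n$, then in $R$, then in $T$, unless stated otherwise.

Measure lengths in units of $\varepsilon$ and masses in units of $1/n$. Near a point $x$, the samples converge to independent Poisson processes of intensities $\rho(x)$ and $\rho(x)(1-\lambda)/\lambda$. The diffusions converge to independent Brownian motions. By uniqueness, the plan $\pi^R$ in a cube is an a.e. continuous function of the points in that cube and of $n/m$. So, for fixed $R$, expectations of the local quantities below converge. A dilation by $\rho(x)^{1/d}$ expresses their limits through those for $\rho\equiv1$.

*Step 1: low frequencies.* Let $S^R$ be the measure $S$ associated with $\pi^R$. For $\rho\equiv1$, the limiting mean of $\varepsilon^{-2}S^R$ per unit volume is $\beta(R)I$, by the symmetries of the cube. Since $\operatorname{tr}S(\mathbb T^d)=F/2$, Theorem 2.4 shows that $\beta(R)$ converges to some $\beta$, and that $\varepsilon^{-2}\mathbb EF\to\mathsf c:=2d\beta$.

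For general $\rho$, put $r=T^{1/4}\varepsilon$. For fixed $R$, let $n$ and then $T$ tend to infinity. The law of large numbers over the cubes gives
$$\varepsilon^{-2}S^R*\chi_r\to\beta(R\rho^{1/d})\rho^{1-2/d}I\quad\text{in }L^1(\Omega\times\mathbb T^d).$$
By Theorem 2.4, $\varepsilon^{-2}S*\chi_r\to\beta\rho^{1-2/d}I$ in $L^1$. By (A.6), this convergence also holds in $L^2$.

By (A.7), we may therefore replace $S$ in (A.10) by $\varepsilon^2\beta\rho^{1-2/d}I\,dx$, with an error $o(\varepsilon^2/\sqrt n)$ uniform in $Z$. The same holds for $S^*$. Let $h$ be $\beta(d-2)\rho^{-2/d}$, centered under $P$. Integration by parts gives
$$2\beta\,\mathbb E\int\rho^{1-2/d}\Delta g\,dx=\mathbb E\langle h,Lg\rangle=\mathbb E\Big[Z\int e^{-tL}h\,dP_n\Big].$$
Moreover $\|U_t\|_\Omega+\varepsilon\sqrt{\gamma_{2t}}/n\lesssim T^{1-d/4}\varepsilon^2/\sqrt n$. With $F_1=\varepsilon^2\int h\,d(P_n+Q_m)$, we conclude that
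$$\|e^{-t\mathcal L}(F-\mathbb EF)-F_1\|_\Omega=o(\varepsilon^2/\sqrt n).\tag{A.19}$$

*Step 2: the variance.* Let
$$\mathcal E_t(F)=\mathbb E[F(1-e^{-t\mathcal L})F]=\int_0^t\mathbb E[\nabla F\cdot\nabla e^{-u\mathcal L}F]\,du.$$
Then $\operatorname{Var}F=\mathcal E_{2t}(F)+\|e^{-t\mathcal L}(F-\mathbb EF)\|_\Omega^2$. By (A.19), the second term produces the second term of $\sigma^2$.

The diffusion has additive noise and a smooth drift, so its flow has Jacobian $I+O(u)$. Hence
$$\mathcal E_t(F^R)=\int_0^t\sum_v\mathbb E\big[\nabla_vF^R(\xi)\cdot(I+O(u))\nabla_vF^R(\xi(u))\big]du .$$
Here $n\varepsilon^{-1}\nabla_vF^R$ is a bounded function of the points in the cube containing $\xi_v$. The Poisson limit and scaling give a function $\kappa$, independent of $\rho$, such that
$$n\varepsilon^{-4}\mathcal E_t(F^R)\to\int\rho^{1-4/d}\,\kappa(R\rho^{1/d},T\rho^{2/d})\,dx .$$

Since $\mathcal E_t(\cdot)\le t\,\mathbb E|\nabla\cdot|^2$, we have $0\le\kappa(R,T)\lesssim T$. For the same reason, Theorem 2.4 gives $n\varepsilon^{-4}|\mathcal E_t(F)-\mathcal E_t(F^R)|\to0$. The case $\rho\equiv1$ then shows that $\kappa(R,T)\to\kappa(T)=\lim_nn\varepsilon^{-4}\mathcal E_t(F)$.

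The function $\kappa(T)$ is nondecreasing. It is bounded, because $\operatorname{Var}F\lesssim\varepsilon^4/n$ by Theorem 2.3 and (A.18). Call its limit $\mathsf a$. Dominated convergence gives $n\varepsilon^{-4}\operatorname{Var}F\to\sigma^2$. Proposition 2.5 with $\rho\equiv1$ gives $\mathsf a>0$.

*Step 3: normality.* By (A.19) and Theorem 2.4, $\sqrt n\,\varepsilon^{-2}(F-\mathbb EF)$ is approximated in $L^2$ by
$$\Psi=\sqrt n\,\varepsilon^{-2}\big[F_1+(1-e^{-t\mathcal L})F^R\big].$$
It suffices to prove that $\Psi$ is asymptotically normal for fixed $R$ and $T$.

Let $\Delta_i$ be the difference produced by replacing $\xi_i$ by an independent copy $\xi_i'$. We have $|\Delta_iF^R|\lesssim\varepsilon^2/n$. Also $\Delta_i\Delta_jF^R=0$ unless one of $\xi_i,\xi_i'$ shares a cube with one of $\xi_j,\xi_j'$. Jensen's inequality transfers the resulting bounds to $e^{-t\mathcal L}F^R$. Thus
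$$|\Delta_i\Psi|\lesssim n^{-1/2},\qquad\Big\|\sum_{i\ne j}|\Delta_i\Delta_j\Psi|\Big\|_\Omega\lesssim n^{-1/2}\quad\text{for each }j.$$

Let $d_i=\mathbb E[\Delta_i\Psi\mid\xi_1,\dots,\xi_i]$ be the martingale differences of $\Psi$. For $i>j$ we have $\Delta_jd_i=\mathbb E[\Delta_j\Delta_i\Psi\mid\xi_1,\dots,\xi_i,\xi_j']$. The dual form of Doob's inequality gives $\|\sum_{i>j}|\Delta_jd_i|\|_\Omega\lesssim n^{-1/2}$. Hence $\|\Delta_j\sum_id_i^2\|_\Omega\lesssim1/n$, and Efron–Stein gives $\operatorname{Var}\sum_id_i^2\lesssim1/n$. The martingale CLT [24, Theorem 3.2] applies along every subsequence on which $\operatorname{Var}\Psi$ converges. ∎

#### Proof of Theorem 2.7

Write $\lessapprox$ for an inequality up to a factor $n^{o(1)}$, valid outside a negligible event. All random quantities below are polynomially bounded, so negligible events do not affect expectations.

By Proposition 2.2, there is a deterministic $\Lambda=n^{o(1)}\varepsilon^{p-1}$ such that optimal potentials are $\Lambda$-Lipschitz outside a negligible event. Let $c(z)=\min(|z|^p,\Lambda|z|)$ and
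$$J=\varepsilon^{-p}\min_\sigma\sum_ic(X_i-Y_{\sigma(i)}).$$
A $\Lambda$-Lipschitz potential is also admissible for $c$, because $\phi(x)+\phi^c(y)\le\phi(x)-\phi(y)$. So $J=n\varepsilon^{-p}\mathcal T_p(P_n,Q_n)$, with the same optimal matching, outside a negligible event. It suffices to study $J$. Always $|\nabla_vJ|\le n^{o(1)}/\varepsilon$.

*Step 1: two-sided operator bounds.* Choose $k$ points of the first sample and $k'$ of the second, and call them *free*. Freeze all the others. Fix two free points at $x$ and $y$, average $J$ over the remaining free points, and center in $x$ and in $y$. This defines kernels $K^{XX}$, $K^{XY}$ and $K^{YY}$, which we view as operators on centered functions in $L^2(P)$. With $A=1+\varepsilon^{-2}L^{-1}$, we claim that
$$0\le K^{XX}\lessapprox\frac Ak,\qquad0\le K^{YY}\lessapprox\frac A{k'},\qquad|\langle h,K^{XY}h'\rangle|\lessapprox\frac{\|A^{1/2}h\|\,\|A^{1/2}h'\|}{\sqrt{kk'}}.\tag{A.20}$$

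For positivity, write $J(x,y)$ for $J$ as a function of $X_1,X_2$ only. Superpose optimal matchings for $J(x_1,x_2)$ and $J(x_3,x_4)$. The alternating path from $x_1$ ends at $x_3$ or $x_4$. Exchanging the matchings along it gives
$$J(x_1,x_2)+J(x_3,x_4)\ge\min\{J(x_1,x_3)+J(x_2,x_4),\ J(x_1,x_4)+J(x_2,x_3)\}.$$
So $J(x,x)+J(y,y)-2J(x,y)$ satisfies the four-point condition. By Buneman's theorem [25], on every finite set it is a tree pseudometric, hence a nonnegative combination of functions $(\mathbf 1_E(x)-\mathbf 1_E(y))^2$. Thus $\iint J(x,y)h(x)h(y)\,dP\,dP\ge0$ for centered $h$. Averaging gives $K^{XX}\ge0$, and likewise $K^{YY}\ge0$.

For the upper bounds, $c$ is a minimum of functions with Hessian at most $C\Lambda/|z|$ where they are active. So Lemma A.1 applies with
$$H_v=C\Lambda\varepsilon^{-p}/\operatorname{dist}(\xi_v,\text{other sample}).$$
The singular set is removable, since it has codimension $d$ and $J$ is Lipschitz. Every ball of radius $\varepsilon$ contains $\lessapprox1$ points, and Hardy's inequality gives
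$$\int_{B_\varepsilon}\frac{|a|^2}{|x|}\lesssim\int_{B_\varepsilon}\big(\varepsilon^{-1}|a|^2+\varepsilon|\nabla a|^2\big).$$
Hence each term on the right side of Lemma A.1 is $\lessapprox\varepsilon^{-2}\|a_v\|^2+\|\nabla a_v\|^2$. Take $a_v=\nabla L^{-1}h$ on the free points of the first sample, and $a_v=\nabla L^{-1}h'$ on those of the second. We get
$$k(k-1)\langle h,K^{XX}h\rangle+k'(k'-1)\langle h',K^{YY}h'\rangle+2kk'\langle h,K^{XY}h'\rangle\lessapprox k\langle h,Ah\rangle+k'\langle h',Ah'\rangle .$$
Together with positivity and a rescaling of $h'$, this proves (A.20).

*Step 2: the variance.* Let $f(x)$ be $J$ with $X_1=x$, centered in $x$. We show that
$$\mathbb E\|f\|^2\lessapprox1.\tag{A.21}$$
Let $\Pi$ project onto the $e_j$ with $0<\omega_j\le\varepsilon^{-2}$. First, $\|(1-\Pi)f\|\le\varepsilon\|\nabla f\|\lessapprox1$.

Next let $a=\nabla L^{-1}h$, and let $\sigma$ be the optimal permutation. The symmetry between the samples gives
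$$2\langle h,\mathbb Ef\rangle=\varepsilon^{-p}\,\mathbb E\big[\nabla c(X_1-Y_{\sigma(1)})\cdot(a(X_1)-a(Y_{\sigma(1)}))\big].$$
We have $|a(x)-a(y)|\lesssim|x-y|\,(\mathsf M|\nabla a|(x)+\mathsf M|\nabla a|(y))$. Both $X_1$ and $Y_{\sigma(1)}$ have law $P$, and $|X_1-Y_{\sigma(1)}|\lessapprox\varepsilon$. The right side is therefore $\lessapprox\|\nabla a\|\lesssim\|h\|$. Thus $\|\mathbb Ef\|\lessapprox1$.

Now reveal $Y_1,\dots,Y_n$ and then $X_n,\dots,X_2$. The martingale increments of $f$ have the form $K(\cdot,\xi_v)$. The kernels are $K^{XY}$ with $k=n$ and $1\le k'\le n$, followed by $K^{XX}$ with $2\le k\le n$ and $k'=0$. So $\mathbb E\|\Pi(f-\mathbb Ef)\|^2$ is the sum of $\mathbb E\|\Pi K\|_{\rm HS}^2$ over these kernels.

The eigenvalues $A_j$ of $A$ are nonincreasing. Since $d\ge5$, Weyl's law gives $\sum_{0<\omega_j\le\varepsilon^{-2}}A_j^2\lesssim n$. In the eigenbasis,
$$\|\Pi K\|^2_{\rm HS}\le\sum_{0<\omega_j\le\varepsilon^{-2}}\ \sum_{l\ge j}(K_{jl}^2+K_{lj}^2).$$

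- For $K^{XY}$, (A.20) shows that the inner sum is $\lessapprox A_j^2/(nk')$.
- For $K^{XX}$, Cauchy–Schwarz for this nonnegative form shows that it is $\lessapprox K_{jj}A_j/k$. Moreover $\mathbb EK_{jj}\lessapprox A_j/n$, by (A.20) with all points free.

The total is $\lessapprox\sum1/k'+\sum1/k$, which proves (A.21). Efron–Stein and Proposition 2.5 now give $\operatorname{Var}J=n^{1+o(1)}$.

*Step 3: normality.* Order the points as $X_1,Y_1,X_2,Y_2,\dots$, and let $d_i=f_i(\xi_i)$ be the martingale differences of $J$. Here $f_i$ is a centered function determined by $\xi_1,\dots,\xi_{i-1}$. We have $|d_i|\le n^{o(1)}/\varepsilon=o(\sqrt{\operatorname{Var}J})$.

Put $\delta=\varepsilon^{1/(2d)}$ and $k=\lceil\delta n\rceil$. By (A.21), the last $2k$ increments have total variance $\lessapprox\delta n$, so they can be discarded. It remains to show that the conditional variances $\|f_i\|^2$ concentrate for $i\le2(n-k)$.

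For $j<i$, write $f_i=f'+K(\cdot,\xi_j)$, where $f'$ does not depend on $\xi_j$. The kernel $K$ is as in Step 1, with free points $\xi_j$ and $\xi_l$, $l\ge i$. Apart from $\xi_i$, at least $k$ points of each sample are free. Therefore (A.20) and Bessel's inequality give
$$\|K\|_{\rm op}\lessapprox\frac1{\varepsilon^2k},\qquad\mathbb E\|K\|^2_{\rm HS}\le\frac{\mathbb E\|f\|^2}k\lessapprox\frac1k .$$
Averaging $K(\cdot,y)$ over a ball of radius $\delta\varepsilon$ in $y$, and using the Lipschitz bound,
$$\sup_y\|K(\cdot,y)\|\lessapprox\delta+\|K\|_{\rm op}(\delta\varepsilon)^{-d/2}\lessapprox\delta+\varepsilon^{d/2-9/4}/\delta\lesssim\delta .$$

The variance of $\|f_i\|^2$ in $\xi_j$ is at most
$$8\|K\|_{\rm op}^2\|f'\|^2+2\sup_y\|K(\cdot,y)\|^2\,\|K\|_{\rm HS}^2 .$$
By Efron–Stein and (A.21),
$$\operatorname{Var}\|f_i\|^2\lessapprox\frac n{\varepsilon^4k^2}+\frac{n\delta^2}k\lesssim\frac{\varepsilon^{d-4}}{\delta^2}+\delta\lesssim\delta .$$
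So $\sum_i\|f_i\|^2$ has standard deviation $\lessapprox n\sqrt\delta=o(\operatorname{Var}J)$. The martingale CLT [24, Corollary 3.1] concludes the proof. ∎

### A.2. Proofs of Section 3

#### Proof of Corollary 3.1

Let $\mathbb E_0$ denote expectation under the null. Under the null, a randomly relabelled sample has the same law as the original one. So Theorem 2.3 and (A.18) approximate $N(F-\mathbb E_0F)$ in probability by finitely many terms of (A.18), for the original sample and for two independent relabellings. The log-likelihood ratio is $N^{-1/2}\sum_ju(Y_j)-\|u\|^2/(2\lambda)+o_{\mathbb P}(1)$. The alternative is thus contiguous, and the approximations remain valid under it.

The three vectors of signed weights are asymptotically orthogonal. The two relabelled ones are also asymptotically orthogonal to the indicator of the second sample. By Le Cam's third lemma, the three families of coefficients $\sqrt N\int e_k\,d(P_n-Q_m)$ converge to independent Gaussian families with unit variances. The means are $-\langle u,e_k\rangle$ for the original sample and $0$ for the other two.

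By Hoeffding's criterion [26, Theorem 15.2.3], the permutation distribution of $N(F-\mathbb E_0F)$ converges in probability to the law in Theorem 2.6(i). That law is continuous and is supported on an interval, so the critical value converges to $q_{1-\alpha}$. This gives the formula. The strict inequality holds because a noncentral chi-square variable is strictly stochastically larger than a central one. ∎
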